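\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\NP}{\mathcal{NP}}
\newcommand{\Prev}{\mathsf{Prev}}
\newcommand{\Chk}{\mathsf{Check}}
\newcommand{\Wit}{\mathsf{Wit}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Bad}{\mathsf{Bad}}
\newcommand{\com}{\mathit{com}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\pf}[1]{\noindent\textbf{Proof} (of #1).}
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\hd}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{Constant-Round Concurrent Zero-Knowledge\\ and Non-Malleability without Public-Keys}
\author{Claude}
\date{Autonomous unpublished manuscript}
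\maketitle

\begin{abstract}
Concurrent zero-knowledge in a constant number of rounds has so far required a setup, such as bare public-keys, or assumptions such as obfuscation. We show that collision-resistant hash functions, secure against polynomial-size circuits, suffice in the plain model. Our argument system for $\NP$ is public-coin and has a straight-line, strict polynomial-time simulator. From the same assumption we obtain constant-round concurrent non-malleable zero-knowledge for $\NP$, again with no setup.
\end{abstract}

\tableofcontents

\section{Introduction}

A protocol deployed on a network runs in many sessions at once, under a schedule chosen by the adversary. Concurrent zero-knowledge (CZK) \cite{DNS98} asks that such an adversary learn nothing from the provers. Concurrent non-malleable zero-knowledge (CNMZK) asks in addition that it know a witness for every new statement that it proves to honest verifiers in the meantime.

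Both notions have been costly in rounds. With black-box simulation, CZK needs $\tilde\Omega(\log n)$ rounds outside $\mathcal{BPP}$ \cite{CKPR01}. Barak's non-black-box simulator \cite{B01} achieves constant rounds, but only for a number of sessions fixed in advance. This is a main reason for studying the bare public-key (BPK) model \cite{CGGM00}. In that model, Yao, Yung and Zhao \cite{YYZ09} obtain constant-round concurrent non-malleability from collision-resistant hash functions (CRHF), and they pose the goal of making the setup as weak as possible. Whether the setup can be dropped under such an assumption has been open even for CZK.

\subsection{Our contributions}

We show that it can. Assume CRHF secure against polynomial-size circuits. Then, in the plain model and for an unbounded polynomial number of sessions:

\begin{itemize}
\item $\NP$ has a \emph{constant-round public-coin CZK argument}, with a straight-line simulator that runs in strict polynomial time (Theorem \ref{thm:czk}).
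\item $\NP$ has a \emph{constant-round CNMZK argument}, in the sense of simulation-extraction (Theorem \ref{thm:cnm}).
\end{itemize}

The obstacle to running Barak's simulator concurrently is that each simulated proof speaks about the generation of earlier proofs. The cost therefore grows exponentially with the nesting depth. We let the simulator's program obtain earlier proofs from an oracle, and certify the oracle's answers by an \emph{unambiguous} interactive proof \cite{RRR16}. The messages of that proof are again oracle answers, which later sessions must certify. Our main observation is that this regress ends. A message of an unambiguous proof is certified by continuing \emph{the same proof} with fresh challenges, and its last message is checked directly. With $\ell=O(1)$ rounds, $m$ sessions thus give rise to only $m^{O(\ell)}$ answers, none harder to compute than the first.

These are feasibility results: the number of rounds and the exponent of the simulator's running time are large constants. Statements may be chosen adaptively at the start of each session. We do not treat the later choice of statements, or the coin-tossing functionality, that \cite{YYZ09} handle with public-keys.

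\subsection{Related works}

From CRHF, the best known round complexity is $\tilde O(\log n)$, both for CZK \cite{PRS02} and for CNMZK \cite{BPS06}. For public-coin CZK in the plain model it is $n^{\epsilon}$ \cite{G13,K15}. Constant-round CNMZK is known in the BPK model \cite{OPV08,YYZ09}.

Constant-round CZK in the plain model is known from $\mathcal P$-certificates \cite{CLP13}, from a knowledge assumption \cite{GS14}, and from differing-inputs obfuscation \cite{PPS15}. The closest work is by Chung, Lin and Pass \cite{CLP15}, who use CRHF, one-way permutations and indistinguishability obfuscation with slightly super-polynomial security. Their program also obtains proofs from an oracle, an idea going back to \cite{DGS09,CLPa13}. They use obfuscation to make those proofs unique and non-interactive. We need neither property.

We use several other known ideas. Error-corrected hashing and committed universal arguments are from \cite{BG08}. Generating the simulator's coins by a pseudorandom chain read backwards is from \cite{CLP13}. Constant-round unambiguous proofs for bounded space are due to Reingold, Rothblum and Rothblum \cite{RRR16}. We need a version with very short challenges, so we give a full construction. It follows the recursion of Chen, Hong, Kalai and Xi \cite{CHKX26}, with a folding step in the manner of \cite{RVW13,AHIV17}. For non-malleability we follow a commitment by the argument of Pass and Rosen \cite{PR05}, as they and \cite{YYZ09} do.

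\section{Preliminaries}

\textbf{Basic notation.} The security parameter is $n$, and $[b]=\{0,\dots,b-1\}$. All hardness and indistinguishability is against polynomial-size circuits. A CRHF key $h$ describes a function $\{0,1\}^{2n}\to\{0,1\}^n$, and every string of the right length is a key. A protocol is \emph{public-coin} if the verifier sends only fresh random strings and fresh hash keys, and decides from the transcript. This is the usual notion when keys are uniform strings.

CRHF imply pseudorandom generators \cite{HILL99} and Naor's commitments \cite{N91}. In the latter, the receiver first sends a random \emph{Naor string}. Commitments are hiding for every such string, and perfectly binding for all but a negligible fraction of them.

\hd{Digests.} To hash a string $A$ of length $2^{o(n)}$, encode it by a Reed--Solomon code of rate $1/2$ over $GF(2^n)$, and build the Merkle tree of the codeword under $h$. The \emph{digest} $D_h(A)$ consists of $|A|$ and the root. An \emph{opening} consists of $A$ and the whole tree. It can be checked in time $\poly(n,|A|)$ and space $\poly(n)$. Two openings of one digest to different strings differ in at least half of the leaves. The two authentication paths of any such leaf contain a collision.

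\begin{fact}[universal arguments \cite{BG08}]\label{f:ua}
Call $w$ a witness for $\gamma=(M,x,t)$, with $t$ in binary, if $M$ accepts $(x,w)$ within $t$ steps, reading $w$ from a read-only tape. Assuming CRHF, there is a constant-round public-coin protocol with verifier time $\poly(|\gamma|)$ such that:
\begin{enumerate}
\item One fixed deterministic machine computes the prover's next message from $\gamma$, the verifier's messages and a read-only $w$. It takes time $\poly(|\gamma|+t)$ and space $\poly(|\gamma|+S)$, where $S$ is the work space of $M(x,w)$. If $w$ is a witness, the verifier always accepts.
\item For every polynomial $p$ there are a polynomial $p'$ and a PPT oracle machine $K$ with the following property. If a polynomial-size $P^*$ is accepted on a long enough $\gamma$ with probability $1/p(|\gamma|)$ or more, then with probability at least $1/p'(|\gamma|)$ over $\xi$, the bits $K^{P^*}(\gamma,i;\xi)$, $i=1,\dots,t$, form a witness.
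\end{enumerate}
\end{fact}

The space bound is our only addition to the statement in \cite{BG08}. It is a known property of the underlying PCP of \cite{BFLS91} (cf.\ \cite{BC12,HR18}), for the following reason. Apply that PCP to the Cook--Levin tableau of $M(x,w)$, any cell of which is found by rerunning $M$. The PCP oracle tabulates the low-degree extension of the tableau and the partial sums of a sum-check. A value of the extension is a sum of polynomially many cells times Lagrange coefficients. A partial sum has polynomially many terms, each computed in time $\poly(|\gamma|)$ from a few values of the extension. So each oracle symbol is computed by a constant number of nested loops. The prover sends only nodes of a Merkle tree over the oracle, and a node is computed depth-first with logarithmically many labels in memory.

\begin{fact}[\cite{B86,HM96}]\label{f:wi}
Assuming CRHF, $\NP$ has a constant-round public-coin statistically witness-indistinguishable (WI) argument of knowledge. For every efficient prover, an expected polynomial-time \emph{emulator} outputs a correctly distributed transcript and, except with negligible probability, a witness whenever the transcript is accepting.
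\end{fact}

\begin{fact}[PRZK \cite{PR05}; see also {\cite[Section 2.1]{YYZ09}}]\label{f:pr}
Assuming CRHF, $\NP$ has a constant-round public-coin argument, indexed by $n$-bit tags, with the following property. Let a PPT adversary receive at most one proof, of a given true statement under a given tag, while giving at most one proof, with a statement and tag of its choice. Then there is an expected polynomial-time simulator that gets only the left statement, the left tag and the adversary's auxiliary input, and outputs a statistically close view. Except with negligible probability, it also outputs a witness for the right statement whenever the right proof in that view is accepting and does not use the left tag.
\end{fact}

Consider a stand-alone PPT prover of PRZK whose auxiliary input $\sigma$ fixes its statement and tag, and let $p(\sigma)$ be its acceptance probability. Let $\Ext(\sigma)$ repeat the simulator of Fact \ref{f:pr} until it finds a witness. Each trial takes expected polynomial time and succeeds with probability at least $p(\sigma)-\negl(n)$. By Wald's identity and Markov's inequality, there is a polynomial $q$ such that for all $\sigma$ and $K$,
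\begin{equation}\label{eq:ext}
p(\sigma)\cdot\Pr[\Ext(\sigma)\text{ takes more than $K$ steps}]\le q(n)/K+\negl(n).
\end{equation}

\section{The Concurrent Man-in-the-Middle Setting in the Plain Model}

Fix an $\NP$-relation with $n$-bit statements. A PPT adversary $\A$ with auxiliary input plays the verifier in polynomially many \emph{left sessions} and the prover in polynomially many \emph{right sessions}. It controls the schedule and announces each statement at the start of its session. The honest provers get their witnesses from a polynomial-size circuit $\Wit$ applied to the current view of $\A$ (cf.\ \cite{LP11}). We consider pairs $(\A,\Wit)$ for which these witnesses are always valid. Predetermined inputs are a special case. The simulator does not get $\Wit$.

An execution consists of $M=\poly(n)$ \emph{steps}. In each step an honest party answers the pending message of $\A$, and $\A$ produces its next message. Messages may be empty, each stage of a protocol begins with a verifier message, and a malformed message aborts its session. A right session is \emph{fresh} if its statement differs from all left statements.

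\begin{definition}[CZK and CNMZK]
An argument is \emph{CZK} if for every $\A$ without right sessions, some PPT simulator, given the auxiliary input, outputs a view indistinguishable from the real one. It is \emph{CNMZK} if for every $\A$, some expected polynomial-time simulator outputs such a view and, except with negligible probability, witnesses for all accepted fresh right sessions in that view.
\end{definition}

\section{Unambiguous Proofs with Short Challenges}\label{s:uip}

This section uses no assumption. Fix a machine $M_0$ with a read-only input tape, and integers $\mu>\nu$. For a power of two $\theta$, put
\[ b=\theta^{2\mu},\qquad N=b^{\nu}. \]
Constants in $O(\cdot)$ may depend on $\mu$. The exponent in $\poly(b)$ does not.

\begin{theorem}\label{thm:uip}
There is a constant $c$, depending only on $M_0$, such that for all $\mu>\nu\ge c$ there are constants $\ell,\theta_0$ and a uniform family of public-coin protocols, one for each $\theta\ge\theta_0$, with inputs $z\in\{0,1\}^N$, transcripts $(a_0,\rho_1,a_1,\dots,\rho_\ell,a_\ell)$, and the following properties.
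\begin{enumerate}
\item $|a_i|=b^c$ and $|\rho_i|=O(\log\theta)$. The \emph{prescribed} messages $a_i=\mathsf P(z,\rho_1,\dots,\rho_i)$ are computable in time $\theta^{O(1)}$ and are always accepted. If $M_0(z)$ halts within $b^{\mu-\nu}$ steps and space $b$, then $\mathsf P(z)$ is its final configuration.
\item The verdict is computable from read-only copies of $z$ and the transcript in time $N^c$ and space $O(\log N)$.
\item (Unambiguity.) Take any partial transcript whose last message $a_i$, $i\ge0$, is the first to differ from the prescribed one. Then every prover continuing from it is accepted with probability at most $1/2$.
\end{enumerate}
\end{theorem}

\subsection{Algebraic setting}

\textbf{The computation.} Let $u$ be the stream of $b^\mu$ symbols that runs cyclically through the pairs $(p,z_p)$, $p\in[N]$. Index it by $[b]^\mu$ in lexicographic order. A \emph{state} is a configuration of $M_0$ of space $b$, with the input head position in binary. It has $s=O(b)$ bits. On symbol $(p,z_p)$, the state makes one move of $M_0$ if the input head is at $p$ and $M_0$ has not halted. Otherwise it is unchanged. The stream thus carries $M_0$ through at least $b^{\mu-\nu}$ moves, or to its halt.

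Each bit of the next state has a formula of size $\poly(b)$. Arithmetizing gives a polynomial map $g(\text{state},\text{symbol})$ over $GF(2)$, with degree and evaluation time $\poly(b)$. From now on states range over all of $\F^s$, where $\F$ is an explicit field $GF(2)[X]/(f)$ with $\deg f=O(\log\theta)$ and $|\F|\ge\theta b^2\deg g$. We identify $[b]$ with a subset of $\F$ for interpolation.

\hd{Boxes and functionals.} A \emph{$j$-box} is a set $I=S_1\times\dots\times S_j$, where each $S_k\subseteq[b]$ has size a power of $\theta$. The $0$-box is a single point. An \emph{array} is a vector-valued function on a box, and its \emph{weight} is the size of its support. A \emph{functional} is a tuple $\varphi$ of maps $\varphi_k:S_k\to\F$, acting by
\[ \varphi(X)=\sum_{i\in I}\varphi_1(i_1)\cdots\varphi_j(i_j)\,X(i). \]
A \emph{claim} about $X$ is an assertion $\varphi(X)=v$. Extending by zeros turns a claim on a sub-box into a claim on the box. We write $\varphi_{\ge k}$ and $\varphi_{>k}$ for the corresponding suffixes of $\varphi$.

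A \emph{random functional} has $\varphi_k(y)=r_k^y$, with independent uniform $r_k\in\F$. It vanishes on a given nonzero array with probability at most $\mu b/|\F|$.

Fix distinct irreducible polynomials $\pi_{k,y}$ over $GF(2)$, for $k\le\mu$ and $y\in[b]$, of degree $O(\log b)$. Take $\deg f$ larger than $\mu$ times their maximum degree. The \emph{checksums} are the $2b^2$ functionals with factors $y\mapsto\pi_{k,y}^{\,e}$, for $e\in[2b^2]$. By unique factorization, the products $\prod_k\pi_{k,i_k}$ are distinct in $\F$ for distinct $i$. The Vandermonde determinant then gives:
\begin{equation}\label{eq:dist}
\text{a nonzero array whose checksums all vanish has weight greater than }2b^2.
\end{equation}
The same holds on any suffix of the coordinates.

For an array of states $X$ on a $j$-box, let $(R_jX)(i)$ be the state reached from $X(i)$ by reading the $b^{\mu-j}$ stream symbols whose index begins with $i$.

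\hd{Reductions.} A \emph{reduction} is a public-coin protocol that starts from claims about an array determined by $X$. It ends with the verifier either rejecting or outputting claims about $X$. The verifier does not see $X$, but may query functionals of $u$. The prescribed prover is deterministic, and the values in the input claims count as its first message. The reduction is \emph{good} if the following hold for every $X$ and all input functionals.
\begin{itemize}
\item The prescribed prover is never rejected and yields only true claims.
\item From any partial transcript ending with the first deviation, every prover is rejected or yields a false claim, except with probability $O(1/\theta)$.
\end{itemize}

\subsection{Construction and analysis}

\begin{lemma}\label{l:red}
For $0\le j\le\mu$ and every $j$-box, there is a good reduction from one claim about $R_jX$ to $O(1)$ claims about $X$. It has $O(1)$ rounds, $O(1)$ queries to $u$, $O(\log\theta)$ coins per round, verifier time $\poly(b)$ for large $\theta$, and prover time $\theta^{O(1)}$.
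\end{lemma}

\pf{Lemma \ref{l:red}} We use downward induction on $j$.

\hd{The case $j=\mu$.} Let $\hat X,\hat u$ interpolate $X,u$ on the box, with individual degrees below $b$. The claim is $v=\sum_i\varphi_1(i_1)\cdots\varphi_\mu(i_\mu)\,g(\hat X(i),\hat u(i))$, and we run a sum-check. In round $k$ the prover sends the polynomial
\[ p_k(y)=\sum_{i_{k+1},\dots,i_\mu}\ \prod_{k'>k}\varphi_{k'}(i_{k'})\cdot g(\hat X,\hat u)(r_1,\dots,r_{k-1},y,i_{k+1},\dots,i_\mu), \]
of degree at most $b\deg g$. The verifier compares $\sum_{y\in S_k}\varphi_k(y)p_k(y)$ with the current value. It picks $r_k\in\F$ and takes $p_k(r_k)$ as the new value. At the end the prover sends $x=\hat X(r)$. The verifier checks that $g(x,\hat u(r))$ is the current value, and outputs the claim $\hat X(r)=x$. Both evaluations at $r$ are functionals.

A false current value forces a wrong $p_k$. A wrong $p_k$ makes the next value false, except with probability $b\deg g/|\F|$. A false last value forces a wrong $x$. So this reduction is good.

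\hd{The case $j<\mu$.} Let $Z(i)=(Z_0(i),\dots,Z_b(i))$ list the states at the ends of the $b$ sub-blocks of block $i$, so that $Z_0=X$ and $Z_b=R_jX$. For any array $Y$ of this shape, define $Y^-(i,t)=Y_t(i)$ and $Y^+(i,t)=Y_{t+1}(i)$ on $I\times[b]$. Then
\begin{equation}\label{eq:char}
Y=Z\iff Y_0=X\ \text{ and }\ Y^+=R_{j+1}Y^-.
\end{equation}
For an input claim $\varphi(R_jX)=v$, the prover sends $\varphi(Z)$ and the verifier compares its last component with $v$. It therefore suffices to give a good reduction from a list of $O(b^2)$ claims about $Z$. We do so by a second induction, on the size of the box.

\begin{description}
\item[Step-1.] The prover sends all checksums of $Z$.

\item[Step-2.] The verifier picks a random functional $(\kappa,\kappa')$ on $I\times[b]$. The prover sends $\kappa(Z)=(v_0,\dots,v_b)$. The verifier outputs the claim $\kappa(X)=v_0$. The parties run the reduction for $j+1$ on the claim
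\[ (\kappa,\kappa')(R_{j+1}Z^-)=\textstyle\sum_t\kappa'(t)v_{t+1}. \]
For each resulting claim $(\psi,\psi')(Z^-)=v$, the prover sends $\psi(Z)=(v'_0,\dots,v'_b)$, and the verifier checks $\sum_t\psi'(t)v'_t=v$.

Let $\Lambda$ list the input functionals, the checksums, $\kappa$ and the $\psi$'s. Each $\varphi\in\Lambda$ now has a claimed value $v_\varphi$.

\item[Step-3.] Put $Z^{(1)}=Z$. For $k=1,\dots,j$, the array $Z^{(k)}$ lives on $S_k\times\dots\times S_j$, and $v_\varphi$ is claimed to equal $\varphi_{\ge k}(Z^{(k)})$. Round $k$ is as follows.
\begin{itemize}
\item The prover sends $v_{y,\varphi}=\varphi_{>k}(Z^{(k)}(y,\cdot))$ for all $y\in S_k$ and $\varphi\in\Lambda$. The verifier checks $v_\varphi=\sum_y\varphi_k(y)v_{y,\varphi}$.
\item The verifier picks $r_k\in\F$. Put $Z^{(k+1)}=\sum_y r_k^yZ^{(k)}(y,\cdot)$, and replace $v_\varphi$ by $\sum_y r_k^yv_{y,\varphi}$.
\item If $|S_k|>\theta^2$, the verifier also picks $S'_k\subset S_k$. This is the image of a fixed subset of size $|S_k|/\theta$ under a random affine bijection of $S_k$, viewed as a finite field. For each $\varphi\in\Lambda$ it \emph{records} the claim that the functional with factors $r_1^y,\dots,r_k^y,\varphi_{>k}$ has value $\sum_{y\in S_k'}r_k^yv_{y,\varphi}$ on the restriction of $Z$ to the box $I_k$. Here $I_k$ is $I$ with $S_k$ replaced by $S'_k$.
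\end{itemize}
After round $j$, the verifier checks that all the values $v_\varphi$ are equal.

\item[Step-4.] For each $k$ with $|S_k|>\theta^2$, the parties recursively reduce the claims recorded on $I_k$. The verifier outputs the resulting claims about $X$.
\end{description}

Each recursive call shrinks a side by a factor $\theta$. So the recursion has depth at most $2\mu^2$ and branching at most $\mu$, and each call adds $O(b^2)$ claims to the list. The complexity bounds and completeness follow. Sampling the bijections from bits adds error $O(1/\theta)$.

It remains to analyze a deviation. Below, ``almost surely'' means except with probability $O(1/\theta)$. The \emph{error} before round $k$ is the vector $e=(v_\varphi-\varphi_{\ge k}(Z^{(k)}))_{\varphi\in\Lambda}$. An array $E$ \emph{explains} $e$ if $\varphi_{\ge k}(E)=e_\varphi$ for all $\varphi\in\Lambda$. Let $\wt(e)$ be the least weight of such an array, or $\infty$ if there is none. Put $\Delta_k=\theta^{2(j+1-k)}\le b$.

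\hd{Claim 1.} \emph{If the first deviation precedes Step-3, then almost surely the verifier rejects, or outputs a false claim, or has $\wt(e)>\Delta_1$ before round 1.}

By (\ref{eq:dist}), at most one array $Y$ differs from $Z$ in at most $b$ places and has the checksums that were sent. It suffices to show that $Y$, if it exists, violates one of the claims in $\Lambda$.

Suppose $Y=Z$. A deviation in the input values, in $\kappa(Z)$ or in some $\psi(Z)$ is itself a violated claim. A first deviation inside the reduction for $j+1$ almost surely leads to rejection or to a false claim about $Z^-$. In the latter case the check in Step-2 forces a false value for some $\psi(Z)$.

Suppose $Y\ne Z$. Then the deviation has occurred, and $Y$ is fixed, before $(\kappa,\kappa')$ is chosen. We may assume that the value sent for $\kappa$ is $\kappa(Y)$. By (\ref{eq:char}), almost surely either the claim $\kappa(X)=v_0$ is false, or the claim given to the reduction for $j+1$ is false \emph{for the array $Y^-$}. The verifier of that reduction never sees its array, so we may apply its guarantee to $Y^-$. Almost surely it rejects or outputs a claim that $Y^-$ violates. Then $Y$ violates the claim for the corresponding $\psi$.

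\hd{Claim 2.} \emph{Suppose that $\wt(e)>\Delta_k$ before round $k$, or that the first deviation is in round $k$. Then almost surely the verifier rejects, or records a false claim, or has $\wt(e)>\Delta_{k+1}$ after round $k$.}

Assume that the check of round $k$ passes, and let $e_y$ be the error in $(v_{y,\varphi})_\varphi$. Arrays explaining the $e_y$ assemble into an array explaining $e$. In the first case this gives $\sum_y\wt(e_y)>\Delta_k$. In the second case $e=0$ and some $e_y\neq0$, and the same bound follows from (\ref{eq:dist}). Write $\Delta=\Delta_{k+1}=\Delta_k/\theta^2$. One of two things must now happen.

\emph{More than $\theta^2$ of the $e_y$ are nonzero.} Each such $y$ lies in $S'_k$ with probability $1/\theta$, and each pair of them with probability at most $1/\theta^2$. By Chebyshev's inequality, $S'_k$ misses them all with probability at most $1/\theta$. If it contains one, then $\sum_{y\in S'_k}r_k^ye_y\ne0$ almost surely, and a recorded claim is false.

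\emph{Some $e_y$ has $\wt(e_y)>\Delta$.} Let $B$ be the set of $r$ for which $\sum_yr^ye_y$ is explained by an array $E(r)$ of weight at most $\Delta$. We show that $|B|\le b^2$, which suffices. Assume $|B|\ge b$. Interpolating from $b$ points of $B$ gives arrays $E_y$ explaining the $e_y$, all supported in one set of size at most $b\Delta$. For $r\in B$, the array $E(r)-\sum_yr^yE_y$ has vanishing checksums and weight at most $(b+1)\Delta\le2b^2$. So it is zero. Since some $E_y$ has weight above $\Delta$, there are $\Delta+1$ positions $i$ at which $\sum_yr^yE_y(i)$ is a nonzero polynomial in $r$. Every $r\in B$ is a root of one of them. Hence $|B|\le(\Delta+1)(b-1)\le b^2$.

\medskip
After round $j$ all the functionals are the identity map on a single point. So the final check passes only if $\wt(e)\le1=\Delta_{j+1}$. By the two claims, a first deviation before Step-4 almost surely leads to rejection, a false output or a false recorded claim. A false recorded claim, or a first deviation in Step-4, is covered by the induction on the box. \eop

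\pf{Theorem \ref{thm:uip}} The message $a_0$ is the state after the whole stream. Apply Lemma \ref{l:red} with $j=0$ and $X$ the initial state. The verifier checks the output claims directly. For large $\theta$ the error is below $1/2$.

Append one more prover message: the complete computation history of this verifier, including the answers to its queries to $u$. It has length $\poly(b)$. The new verdict accepts if and only if this message is the true history and is accepting. So a first deviation in the new message is always rejected, and earlier deviations are treated as before.

Successive configurations can be compared in logarithmic space. The symbol $u(i)$ depends only on the last $\nu$ coordinates of $i$. Hence $\varphi(u)$ is a product of $\mu-\nu$ sums of $b$ terms and one sum of $N$ terms. It is computable in space $O(\log N)$ and time polynomial in $N$, with an exponent independent of $\mu$ and $\nu$. Finally, pad all messages to a common length and reject wrong padding. \eop

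\section{Certifying Programs that Query Their Own Prover}\label{s:cert}

\textbf{High-level overview.} As in \cite{B01}, the prover commits to a program $\Pi$, receives a random string $r$, and argues that $\Pi$ outputs $r$ given a short hint. Our $\Pi$ may ask an oracle for any message of $\mathsf P$ on an input that contains a prefix of its own history. We take $M_0$ to be the prover of the universal argument. So $\Pi$ can obtain the universal arguments of earlier sessions without computing them. In the current session, every answer is tested by continuing its proof with fresh challenges. An input of $\mathsf P$ has length $N=b^\nu$, but an answer has length only $b^c$. With $\nu\gg c$, the whole history of $\Pi$ fits into one input.

\subsection{Programs and histories}

Let $M_0$ be the following machine. Its input is a padded pair $\langle a,W\rangle$, where $a$ consists of an instance $\gamma$, some verifier messages and a string $O$. It computes the prover's next message in Fact \ref{f:ua} for the witness $(O,W)$. The machine $M_0$ is fixed once and for all, since the machine being argued about is part of $\gamma$.

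Let $c$ be given by Theorem \ref{thm:uip}. The constants $\nu$ and $\mu$, and with them $\ell$ and $\theta_0$, are chosen in the proof of Lemma \ref{l:online}. We call a constant \emph{absolute} if it depends on none of these, nor on any adversary. Fix also a polynomial $\lambda=\lambda(n)$ and a polynomial-time map $\Prev$ on $\lambda$-bit strings. A sequence of \emph{hints} $y_1,y_2,\dots\in\{0,1\}^\lambda$ is a \emph{chain} if $y_{k-1}=\Prev(y_k)$ for all $k>1$.

A fixed deterministic universal machine runs a program $\Pi$ on input $(1^n,\theta,\Pi)$. Besides ordinary steps, it can \emph{read a hint}, \emph{output} a string, or \emph{ask a query} and receive a $b^c$-bit answer. A \emph{history} $W$ is a sequence of its configurations, starting from the initial one, with arbitrary hints and answers. Let $W_j$ be the prefix of $W$ that ends with the $j$-th output.

A query of \emph{depth} $i\le\ell$ has the form $q=(a,j,\rho_1,\dots,\rho_i)$. Each $\rho_k$ has $n$ bits, of which $\mathsf P$ uses a prefix. The \emph{instance} $z(q)$ is $\langle a,W_j\rangle$ padded to $N$ bits. The \emph{parent} of $q$ is obtained by dropping $\rho_i$.

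A history is \emph{well-formed} if its hints form a chain and every query is new, refers to an output already made, has an instance that fits into $N$ bits, and comes after its parent if it has one. It is \emph{correct} if, in addition, every query $q$ is answered by $\mathsf P(z(q),\rho_1,\dots,\rho_i)$.

\subsection{The certification protocol}

\begin{description}
\item[Stage-1.] $V$ sends a hash key $h$. $P$ sends a power of two $\theta\in[\theta_0,2^{\sqrt n}]$ and a digest $D_h(\Pi)$.
\item[Stage-2.] $V$ sends a random $r\in\{0,1\}^{\lambda+3n}$. $P$ sends a digest $D_h(A_0)$.
\item[Stage-3.] For $k=1,\dots,\ell$: $V$ sends random $n$-bit strings $\rho^e_k$, $e\in[n]$, and $P$ sends a digest $D_h(A_k)$.
\item[Stage-4.] $P$ gives a universal argument for $\gamma=(\Chk,\text{the transcript so far},N^{c_1})$. The machine $\Chk$ accepts a witness $(O,W)$ if $\Pi$, the $A_k$ and $W$ have length at most $N$ and the following hold.
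\begin{enumerate}
\item[(C1)] $O$ opens all the digests. The trees come first, so their positions are determined by $\gamma$.
\item[(C2)] $W$ is a well-formed history of $\Pi$ that ends with its $j$-th output, and this output is $r$. The string $A_0$ consists of $j$ and the list of hints and answers in $W$.
\item[(C3)] Each $A_k$, $k\ge1$, is a table with a $b^c$-bit entry $A_k[q,e]$ for every query $q$ of $W$, in order, and every $e\in[n]$. For all $q$ and $e$, the verdict of Theorem \ref{thm:uip} accepts $z(q)$ with the following transcript. It starts with the challenges in $q$, interleaved with the answers in $W$ to the ancestors of $q$ and to $q$. If $q$ has depth $i$, it continues with $\rho^e_k,A_k[q,e]$ for $k=i+1,\dots,\ell$.
\end{enumerate}
\end{description}

All messages are padded to fixed lengths $\poly(n)$. The machine $\Chk$ compares configurations, checks openings, evaluates $\Prev$, and runs the verdict on strings that it reads in place. So it uses space $\poly(n)$. Once $N$ exceeds a fixed polynomial in $n$, it takes time at most $N^{c_1}$ for an absolute constant $c_1$, and this is the constant used in Stage-4. By Fact \ref{f:ua}, $M_0$ then needs space $\poly(n)$ and time at most $N^{c_2}$ on such instances, for an absolute constant $c_2$.

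\begin{lemma}\label{l:sound}
Every polynomial-size prover is accepted in the certification protocol with only negligible probability.
\end{lemma}

\pf{Lemma \ref{l:sound}} Consider first the \emph{open game}. It consists of Stages 1--3, with an unbounded prover who sends $\Pi,A_0,\dots,A_\ell$ in the clear. The prover wins if some $W$ of length at most $N$ satisfies (C2) and (C3). There is at most one candidate for $W$, and it is determined by $\theta$, $\Pi$ and $A_0$.

A correct answer is determined by the history before it. So, given $\theta$ and $\Pi$, a correct $W$ is determined by $j$, the number of hints and the last hint. This leaves at most $2^{\lambda+2n}$ possible outputs, all fixed before $r$ is chosen. Hence the prover wins with a correct $W$ with probability at most $2^{-n}$.

Suppose that $W$ is not correct, and let $q$ be its first wrongly answered query. The ancestors of $q$ have the same instance and were answered correctly. So $q$ defines a partial transcript ending with the first deviation, and it is fixed before Stage-3. Condition (C3) requires the prover to win $n$ parallel continuations of it with independent challenges. The value of a public-coin game is multiplicative under parallel repetition \cite[Appendix C.1]{G99}. By unambiguity, the prover succeeds with probability at most $2^{-n}$. The open game thus has value at most $2^{1-n}$.

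Now let a deterministic polynomial-size $P^*$ be accepted with non-negligible probability. A \emph{run} consists of Stages 1--3 with $P^*$ and a choice of coins for the extractor of Fact \ref{f:ua}. It is \emph{successful} if the extractor's bits, for the residual prover, form a witness. This has non-negligible probability. The witness may be super-polynomially long, but each of its bits is efficiently computable.

Fix one of the $\ell+2$ digests, and let $\tau$ be the transcript up to and including it. Let $A(\tau)$ be the string to which a successful run extending $\tau$ most probably opens this digest. Let $\beta(\tau)$ be the conditional probability that the run succeeds with another string. Two independent runs extending $\tau$ both succeed, with different strings, with probability at least $\beta(\tau)^2$. Extracting from both the authentication path of one random leaf then gives a collision under $h$ with probability at least $1/2$, in polynomial time. Hence $\mathbb E[\beta]^2\le\mathbb E[\beta^2]$ is negligible.

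So, with non-negligible probability, a run succeeds and opens every digest to its string $A(\tau)$. But then the strategy that sends $A(\tau)$ in place of each digest wins the open game with non-negligible probability, a contradiction. \eop

An \emph{environment} $E$ of size $m$ is a deterministic interactive machine whose description length and total running time are at most $m$. It plays the verifier in any number of concurrent executions of the certification protocol, with arbitrary messages of the right lengths. It may ask for the next hint at any time.

\begin{lemma}\label{l:online}
For suitable constants $\nu$ and $\mu$, there is a deterministic prover with the following property. It is given an environment $E$ of size $m=\poly(n)$, and it sees each hint only when $E$ asks for it. It runs in time $\poly(n,m)$. If the hints read so far form a chain, then every execution completed so far is accepting.
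\end{lemma}

\pf{Lemma \ref{l:online}} The program $\Pi$ contains $E$ and runs it, reading a hint whenever $E$ asks for one. It keeps a list of its hints, queries and answers, and never repeats a query. It answers the messages of a session as follows.
\begin{itemize}
\item In Stage-1 it sends $\theta$ and the digest of its own description, which is part of its input.
\item In Stage-2 it outputs $r$. Say that this is its $j$-th output. It forms $A_0$ as in (C2) and sends its digest.
\item In round $k$ of Stage-3, it takes each query $q$ asked before the $j$-th output, of depth $i<k$, and each $e\in[n]$. It sets $A_k[q,e]$ to the answer to $(q,\rho^e_{i+1},\dots,\rho^e_k)$. The parent of this query is $q$ or was obtained in round $k-1$. Unused entries are zero. It sends the digest of $A_k$.
\item In Stage-4 it asks the depth-0 query $(a,j)$, where $a$ consists of $\gamma$, the verifier's messages in this stage, and the openings $O$. It reads its reply off the answer.
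\end{itemize}
Our prover emulates $\Pi$, stores the history, and answers each query by running $\mathsf P$.

There are at most $m$ queries of depth 0. Every other query extends one of them by at most $\ell$ challenges, each among the at most $m$ challenges sent by $E$. So the number of queries is at most
\[ Q=(m+1)^{\ell+1}, \]
\emph{whatever the value of $\theta$}. Let $p(n)$ be a fixed polynomial that exceeds $n$, $\lambda$, $\ell$, the length of the code of $\Pi$ apart from $E$, and all the $\poly(n)$ costs above. Take the least power of two $\theta\ge\theta_0$ with $b\ge Q+p(n)$. It is polynomial in $n$, hence at most $2^{\sqrt n}$ for large $n$.

The program never writes down a history, and $A_0$ lists answers but not queries. So no string $a$ contains an earlier one. Each $A_k$ has length $O(b^{c+2})$, and each $a$ has length at most $b^{c+4}$. The work of $\Pi$ is to run $E$, and to store, compare and hash at most $b^2$ objects of this size. Its total time is therefore at most $b^{c_3}$, for an absolute constant $c_3\ge c+4$. Its history has length $O(b^{2c_3})$. Set
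\[ \nu=2c_3+1,\qquad \mu=\nu(c_2+1). \]
These choices are not circular: $c,c_1,c_2,c_3$ are absolute, and $\ell$ affects only how large $b$ must be.

Every instance now fits into $N$ bits, so the history is well-formed and correct. By completeness in Theorem \ref{thm:uip}, $(O,W_j)$ is a witness for $\gamma$ in every session. The machine $M_0$ halts within $N^{c_2}=b^{\mu-\nu}$ steps and space $b$. So the replies in Stage-4 are those of the honest prover of Fact \ref{f:ua}, and they are accepted. Finally, each of the $Q$ queries costs time $\theta^{O(1)}=\poly(n,m)$. \eop

\section{Constant-Round CZK in the Plain Model}\label{s:czk}

Let $G$ be a pseudorandom generator. We write $G(s_k)=(s_{k-1},R_k)$, where the seeds have $n$ bits and $R_k$ is long enough to serve as the coins of one step. Hints have the form $y_k=(k,s_k)$, with $\Prev(y_k)=(k-1,s_{k-1})$ and $\lambda=2n$. On common input $x$, the protocol is as follows.

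\begin{description}
\item[Stage-1 (preamble).] $V$ sends a Naor string and then plays the verifier of the certification protocol. In place of each prover message, $P$ sends a commitment to a string of zeros of the same length. $V$ makes no decision.
\item[Stage-2.] $P$ proves by the WI argument of Fact \ref{f:wi} that it knows a witness for $x$ or a \emph{trapdoor}. A trapdoor is a list of openings of the commitments of the preamble which, with the messages of $V$, form an accepting transcript of the certification protocol.
\end{description}

\begin{theorem}\label{thm:czk}
Assuming CRHF, this protocol is a constant-round public-coin CZK argument of knowledge for $\NP$. Its simulator is straight-line and runs in strict polynomial time.
\end{theorem}

\pf{Theorem \ref{thm:czk}} Completeness and the round complexity are immediate.

\hd{Soundness and knowledge.} It suffices to show that, for every polynomial-size $P^*$, the emulator of Stage-2 outputs a trapdoor with only negligible probability. Suppose not. Truncate the emulator to polynomial time and fix a binding Naor string, so that a trapdoor is still found with probability $\epsilon\ge1/\poly(n)$ for infinitely many $n$.

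Let $L$ be the number of commitments. Call a prefix of the preamble that ends with a commitment \emph{rich} if, given this prefix, a trapdoor is found with probability at least $\epsilon/2L$. With probability at least $\epsilon/2$, all $L$ prefixes are rich.

We build a prover for the certification protocol. It forwards each verifier message to $P^*$ and gets a commitment. It then samples $2Ln/\epsilon$ continuations, and sends the value to which any trapdoor found opens that commitment. If all prefixes are rich, then except with negligible probability it sends exactly the committed values. These form an accepting transcript, because the last prefix has a trapdoor. This contradicts Lemma \ref{l:sound}.

\hd{The description of the simulator.} The environment $E$ contains $\A$, its auxiliary input and its randomly chosen coins. It carries out the $k$-th step as follows, and we call this a \emph{simulated step}.
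\begin{enumerate}
\item If the pending message belongs to a preamble, $E$ passes it to the certification prover and obtains a \emph{plaintext} reply.
\item Only then does $E$ ask for the hint $y_k$, from which it computes $R_k$.
\item Using coins $R_k$, it commits to the plaintext, or computes the next message of Stage-2 with the trapdoor as witness. It gives the result to $\A$.
\end{enumerate}
The simulator picks $s_M$ at random, computes the chain $y_1,\dots,y_M$, runs the prover of Lemma \ref{l:online} with $E$, and outputs the view of $\A$. By that lemma, it runs in strict polynomial time and has a trapdoor for every completed preamble. It does not rewind $\A$.

\hd{Analysis of the simulation.} Call a left session \emph{fake} if its preamble ends in a simulated step, and \emph{real} otherwise. An \emph{honest step} uses fresh coins. In a preamble it commits to zeros. After the preamble it uses the trapdoor in a fake session, and the witness from $\Wit$ in a real one. Define the following experiments.
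\begin{description}
\item[$H_k$:] The seed $s_k$ is uniform. The first $k$ steps are simulated, and the others are honest.
\item[$H'_k$:] As $H_k$, but $(s_{k-1},R_k)$ is uniform.
\item[$H''_k$:] As $H'_k$, but if step $k$ ends a preamble, that session is declared real.
\end{description}
Then $H_0$ is the real execution and $H_M$ is the simulation.

The plaintext of step $k$ depends only on $E$ and $y_1,\dots,y_{k-1}$, and a trapdoor consists only of plaintexts and coins. So $H_k$ uses $s_k$ only through $G(s_k)$, and $H_k$ is indistinguishable from $H'_k$.

The experiments $H'_k$ and $H''_k$ differ only in the witness used in one WI argument. That argument lies wholly after step $k$ and uses fresh coins. So they are statistically close.

The experiments $H''_k$ and $H_{k-1}$ differ only in the value committed at step $k$, if there is one. That commitment uses fresh coins. Its session is never fake, so its opening is never used. They are indistinguishable by hiding.

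A hybrid argument over $k$ completes the proof. \eop

\section{Constant-Round CNMZK in the Plain Model}

\textbf{High-level overview.} We insert a non-malleable commitment to the witness after the preamble. The hybrids above change one left session at a time, at a moment when all later coins are truly random. So non-malleability for one left and one right session is enough. The new difficulty is that the simulated right verifiers use pseudorandom coins, while extraction needs fresh ones. We solve it by letting the hints carry the challenges of one right session.

\subsection{Implementation}

\begin{description}
\item[Stage-1.] The preamble of Section \ref{s:czk}, with the hints described below.
\item[Stage-2.] $P$ sends a commitment $\com$ to its witness, under the Naor string of Stage-1. It proves by PRZK, with tag $x$, that it knows an opening of $\com$.
\item[Stage-3.] $P$ proves by the WI argument that it knows an opening of $\com$ to a witness for $x$, or a trapdoor.
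\end{description}

Besides the hints $(k,s_k)$ we allow \emph{forked hints} $(k,s'_k,j,s_j,\mathit{log})$ with $j<k$. Here $\mathit{log}$ lists verifier messages of one execution of PRZK, each with a step number at most $k$. If $k>j+1$, then $\Prev$ decrements $k$, replaces $s'_k$ by $s'_{k-1}$, and deletes any entry of $\mathit{log}$ for step $k$. If $k=j+1$, it returns $(j,s_j)$.

The statement of PRZK consists only of the Naor string and $\com$. So the length of $\mathit{log}$ does not depend on $\lambda$, and we can fix a polynomial $\lambda$ large enough for all hints.

\begin{theorem}\label{thm:cnm}
Assuming CRHF, this protocol is a constant-round CNMZK argument for $\NP$.
\end{theorem}

\subsection{Analysis}

The soundness proof of Theorem \ref{thm:czk} applies unchanged. It shows that if a stand-alone verifier accepts, then $\com$ contains a witness for $x$, except with negligible probability.

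\hd{The description of the simulator.} We extend $E$ in three ways.
\begin{itemize}
\item A fake left session commits to zeros in Stage-2, gives the PRZK proof honestly, and uses the trapdoor in Stage-3.
\item $E$ plays the right verifiers, with coins $R_k$ in step $k$. Their Naor strings, however, are sampled truly at random and built into $E$. We assume throughout that these strings are binding, which fails with negligible probability.
\item Given a forked hint, $E$ derives $R_k$ from $s'_k$. If $\mathit{log}$ has an entry for step $k$, it sends that entry as its reply.
\end{itemize}
Honest steps and the experiments $H_k,H'_k,H''_k$ are extended accordingly.

Let $\sigma_j$ be the state after step $j$. It consists of the view of $\A$, its pending message, and the data that later honest steps need. It does not include the preamble openings of sessions that are not fake. If the first $j$ steps are simulated, then $(E,y_j)$ determines $\sigma_j$. Let $J_i$ be the index $j$, if there is one, for which the pending message of $\sigma_j$ is the commitment $\com$ of right session $i$.

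The experiment $F_{i,j}$ runs the first $j$ steps of $H_j$. It then continues with simulated steps, using forked hints built from an independent uniform seed $s'_M$. The PRZK challenges of right session $i$ are now sampled afresh and entered into $\mathit{log}$. All the hints together form a chain, so Lemma \ref{l:online} applies. When $J_i=j$, taking these challenges from an outside verifier turns the continuation into a stand-alone PRZK prover with auxiliary input $(E,y_j,i)$. We call it the \emph{forked prover}. It needs no left witnesses.

The process $S_0$ runs $H_M$. For each accepted fresh right session $i$, it runs $\Ext$ on the forked prover at $j=J_i$, and so obtains the value in that session's commitment. It outputs the view and these values. We show that $S_0$ has the required output, and then bound its running time.

\hd{Simulatability.} Let $\Bad_i$ be the event that right session $i$ is accepted and fresh, but its commitment does not contain a witness for its statement.

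\begin{lemma}\label{l:switch}
Fix an execution through a step $k$ that ends a left preamble, and let all later steps be honest. Whether that session is fake or real, the pair consisting of the final view and the indicator of $\Bad_i$ has indistinguishable distributions.
\end{lemma}

\pf{Lemma \ref{l:switch}} Let $x$ and $w$ be the statement and witness of that session. Consider the intermediate experiment in which it commits to $w$ but uses the trapdoor in Stage-3. By statistical WI, this is statistically close to the real case. It remains to compare commitments to zeros and to $w$ when the trapdoor is used.

The opening of this left commitment is then used only in its PRZK proof. Regard the rest of the experiment as a man-in-the-middle $B$ who receives that proof, under tag $x$. If the commitment of right session $i$ does not yet appear in $\sigma_k$, then $B$ also relays the PRZK proof of that session to an outside verifier. Otherwise $B$ gives no proof, and the value in that commitment is a fixed piece of non-uniform advice.

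The view of $B$ determines $\Bad_i$. So replacing $B$ by its simulator from Fact \ref{f:pr} changes the pair by a negligible statistical distance. In the simulated execution, $\Bad_i$ is efficiently decidable. Indeed, the committed value is either the advice, or it is extracted, since a fresh session has a tag other than $x$. The simulator does not use the left opening. Truncating it to polynomial time, any non-negligible distinguishing advantage contradicts hiding. \eop

\begin{lemma}\label{l:ind}
The view in $H_M$ is indistinguishable from the real view. For $1\le j<k\le M$, the triple $(E,y_j,\mathrm{view})$ in each of $H_k$, $H'_k$, $H''_k$ and $F_{i,j}$ is indistinguishable from that in $H_j$.
\end{lemma}

\pf{Lemma \ref{l:ind}} Use the hybrid argument of Theorem \ref{thm:czk}, with Lemma \ref{l:switch} in place of WI. For the second assertion, only steps after $j$ are changed. Each reduction knows $E$ and $y_j$, so it can give them to the distinguisher. For $F_{i,j}$, apply the same hybrids to the chain $s'_M,\dots,s'_{j+1}$. The reductions sample the logged challenges themselves. Once all steps after $j$ are honest, the experiment is $H_j$. \eop

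\hd{Knowledge extraction.}

\begin{lemma}\label{l:bad}
In $H_M$, every event $\Bad_i$ has negligible probability.
\end{lemma}

\pf{Lemma \ref{l:bad}} In $H_0$ this follows from stand-alone soundness. By Lemma \ref{l:switch}, the probabilities in $H'_k$ and $H''_k$ are negligibly close. For the other two transitions, we replace $\Bad_i$ by an efficiently decidable event.

When $J_i=j$, continuing from $\sigma_j$ with honest steps defines another stand-alone PRZK prover, which uses $\Wit$. Run $\Ext$ on this prover for $K$ steps, where $K$ is a polynomial. Let $T_j$ be the event that $J_i=j$, the PRZK proof of session $i$ is accepted in the experiment, and this run of $\Ext$ does not finish. We claim that in each of $H_k$, $H'_k$ and $H''_k$,
\[ \Pr[T_j]\le q/K+\negl(n). \]
For $j\ge k$, the experiment continues from $\sigma_j$ exactly as this prover does, so the claim is (\ref{eq:ext}). For $j<k$, the event $T_j$ is an efficient randomized test of $(E,y_j,\mathrm{view})$. Lemma \ref{l:ind} transfers it to $H_j$, where (\ref{eq:ext}) applies.

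Let $\Bad_i^K$ be the event that session $i$ is accepted and fresh, and that $\Ext$ returns an opening to a non-witness within $K$ steps. By binding and the claim, its probability is within $Mq/K+\negl(n)$ of that of $\Bad_i$. The reduction to $G$ between $H_k$ and $H'_k$ knows every state $\sigma_j$. So does the reduction to hiding between $H''_k$ and $H_{k-1}$. Both can therefore test $\Bad^K_i$. Hence each transition changes $\Pr[\Bad_i]$ by at most $2Mq/K+\negl(n)$. As $K$ is an arbitrary polynomial, the change is negligible. \eop

By Lemmas \ref{l:ind} and \ref{l:bad}, the view in $S_0$ is indistinguishable from the real one, and the values that $S_0$ extracts are witnesses except with negligible probability.

\hd{Expected polynomial time.} Consider the event that $J_i=j$, the PRZK proof of session $i$ is accepted, and $\Ext$ on the forked prover takes more than $K$ steps. In $F_{i,j}$ it has probability at most $q/K+\negl(n)$, by (\ref{eq:ext}). For polynomially bounded $K$ it is an efficient test of $(E,y_j,\mathrm{view})$. So Lemma \ref{l:ind} gives the same bound in $H_M$. Summing over $i$ and $j$, there is a polynomial $q'\ge2$ such that, for every polynomially bounded $K$,
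\begin{equation}\label{eq:tail}
\Pr[S_0\text{ takes more than $K$ steps}]\le q'/K+\negl(n).
\end{equation}
This alone does not bound the expectation. We finish with an estimation step in the spirit of \cite{GK96}.

\begin{lemma}\label{l:time}
If a process $S_0$ satisfies (\ref{eq:tail}), then some expected polynomial-time algorithm $S$ has statistically close output.
\end{lemma}

\pf{Lemma \ref{l:time}} The algorithm $S$ runs a main copy of $S_0$ in phases $a=0,\dots,n$. In phase $a$ it advances the main copy to $2^a$ steps, and returns its output if it halts. Otherwise it runs $n2^a$ independent copies, each for at most $2^a$ steps. It gives up if more than $4q'n$ of them fail to halt. It also gives up after phase $n$.

Let $\tau_a$ be the probability that $S_0$ takes more than $2^a$ steps. Let $a^*$ be the first $a$ with $\tau_a>8q'2^{-a}$, or $\infty$ if there is none. A phase $a\le a^*$ is entered with probability at most $16q'2^{-a}$. In it, each copy takes at most $1+\sum_{a'<a}2^{a'}\tau_{a'}\le1+8q'n$ steps in expectation. So these phases have polynomial expected cost. By the Chernoff bound, phase $a^*$ is passed with probability at most $e^{-q'n}\le e^{-2n}$. The later phases cost $4^n\poly(n)$ in total. Hence $S$ runs in expected polynomial time.

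Fix a polynomial $K$. By (\ref{eq:tail}), for large $n$ we have $\tau_a\le2q'2^{-a}$ whenever $2^a\le2K$. In each such phase, the test makes $S$ give up with probability at most $e^{-2q'n/3}$. So $S$ gives up with probability at most $q'/K+\negl(n)$. Since $K$ is arbitrary, this probability is negligible. In all other cases $S$ returns the output of the main copy. \eop

The algorithm $S$ is the required simulator, and Theorem \ref{thm:cnm} follows. \hfill$\square$

\end{document}
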